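\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}\newcommand{\bP}{\mathbb P}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\n}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}\newcommand{\ft}{\mathfrak t}\newcommand{\fp}{\mathfrak p}
\newcommand{\1}{\mathbf 1}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Km}{K_{\min}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\per}{per}
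\DeclareMathOperator{\Evol}{Evol}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Lie groups for symmetrizable Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $\fk$ is the unitary form of a symmetrizable Kac--Moody algebra, then the series whose principal homogeneous components decay rapidly form a Fr\'echet--Lie algebra $\fk^\infty$. We show that $\fk^\infty$ is always the Lie algebra of a regular Fr\'echet--Lie group $G$. This covers all symmetrizable indefinite types, such as $E_{10}$. The integrable highest weight modules extend to smooth unitary representations of $G$, the Kac--Peterson group is dense, and $G/T$ has the weak homotopy type of the algebraic flag variety. We also compute the periods of the Cartan $3$-form on $G$ and use them to integrate the affinization of $\fk^\infty$.
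\end{abstract}

\section*{Introduction}

The unitary form of a Kac--Moody algebra of finite type is the Lie algebra of a compact Lie group. In affine type, a completion of it is the Lie algebra of a Fr\'echet--Lie group, built from a twisted loop group by a central extension and a rotation (\cite{PS86}, \cite{GW84}). The remaining algebras, those of indefinite type, grow exponentially and are not known to be algebras of sections. It is an old problem whether they, too, belong to Lie groups (cf.\ \cite{Ne06}, \cite{GN26} for the general integrability problem).

Several substitutes are available. Kac and Peterson constructed a topological group generated by copies of $\SU_2$, together with its flag variety (\cite{PK83}, \cite{KP85}), and they proved norm estimates for the bracket (\cite{KP84}). Suto (\cite{Su88}, \cite{Su91}) and Rodriguez-Carrington (\cite{Ro89}) studied completions of the unitary form and exponentiated their elements to operators. Leslie obtained diffeological groups (\cite{Le03}). These constructions do not provide charts. To our knowledge, no Lie group structure has been found for any indefinite type. In the present paper we construct one for every symmetrizable type.

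Our period calculation follows the work of Neeb and Wockel on gauge groups \cite{NW09}. They split an integrability problem into two parts. The adjoint action is integrated by means of the cocycle $g\mapsto g.\theta-\theta$, which records how a gauge transformation moves a connection $\theta$. The periods are reduced to loop groups, then to the Cartan $3$-form, and finally to subgroups $\SU_2$. The first part has an analog without a base manifold if the generator $D$ of the principal gradation takes the role of the connection. For us the cocycle
$$g\mapsto \Ad(g)D-D$$
does more than lift an action: its root components form a chart of $G/T$. The reason is that $\ad D$ is invertible on the sum of the root spaces and its inverse gains one derivative, which is exactly what the bracket loses.

With the notation explained below, our main result reads as follows.

\begin{main}\label{A}
For each symmetrizable generalized Cartan matrix of size $n$ and rank $l$, there is a connected regular Fr\'echet--Lie group $G$ with Lie algebra $\fk^\infty$ and the following properties.
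\begin{description}
\item[\rm(1)] For each dominant $\Lambda\in\h_\Z^*$, the module $L(\Lambda)$ integrates to a smooth action of $G$ on $L(\Lambda)^\infty$ preserving the scalar product.
\item[\rm(2)] The Kac--Peterson group $\Km$ is dense in $G$, and the map $\Km/T\to G/T$ from the algebraic flag variety is a weak homotopy equivalence.
\item[\rm(3)] $\pi_1(G)\cong\Z^{n-l}$, $\pi_2(G)=0$, and $\pi_3(G)$ is generated by the homomorphisms $\SU_2\to G$ attached to the simple roots.
\end{description}
\end{main}

The period calculation leads to Lie groups for the affinizations of these algebras.

\begin{main}\label{B}
Let $\kappa=-(\cdot|\cdot)$ be the invariant form on $\fk^\infty$ with $(\alpha_j^\vee|\alpha_j^\vee)=2\varepsilon_j$, and let $\tilde G$ be the universal covering group of $G$. Then the cocycle
$$\omega(f_1,f_2)=\int_0^1\kappa(f_1,f_2')\,dt \quad\mbox{on}\quad C^\infty(\bS^1,\fk^\infty)$$
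has the period group $4\pi^2\sum_j\Z\varepsilon_j$. It integrates to a central Lie group extension of $C^\infty(\bS^1,\tilde G)$ if and only if the $\varepsilon_j$ are commensurable. This is always the case for an indecomposable matrix.
\end{main}

The restriction to the unitary form cannot be dropped for this completion (Remark~\ref{rem:opt}). The method also yields a Lie group for the maximal compact subalgebra of the split real form (Corollary~\ref{cor:split}). We do not treat non-symmetrizable matrices.

The paper is organized as follows. Section~\ref{s1} introduces the completions. In Section~\ref{s2} we define $G$ as a group of evolution operators, using the energy method as it is familiar from the Virasoro algebra (cf.\ \cite{TL99}). Section~\ref{s3} contains the main point, the construction of the chart. It combines Moser's path method \cite{Mo65} with a normal form modelled on the classification of connections on the circle (\cite{Fr84}, \cite[Ch.~4]{PS86}). In Section~\ref{s4} we determine the homotopy type of $G/T$, and in Section~\ref{s5} the periods. Two appendices contain the basic estimate and the results that we quote.

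\subsection*{Notation and conventions}

Lie groups are modelled on locally convex spaces as in \cite{Mi84}. We put $I=[0,1]$ and write $\delta(f)=df\cdot f^{-1}$ for right logarithmic derivatives. A Lie group is \emph{regular} if each smooth curve $\xi$ on $I$ in its Lie algebra is $\delta(\gamma)$ for a smooth curve $\gamma$ starting in $\1$, and $\gamma(1)$ depends smoothly on $\xi$.

For Kac--Moody algebras we follow \cite{Ka90}. We realize the given matrix over a lattice $\h_\Z$ of rank $2n-l$, so that the coroots $\alpha_1^\vee,\dots,\alpha_n^\vee$ are part of a basis and the simple roots $\alpha_j\in\h_\Z^*$ are linearly independent. Let $\g=\n_-\oplus\h\oplus\n_+$ be the complex Kac--Moody algebra, with Chevalley generators $e_j,f_j$. Its invariant form $(\cdot|\cdot)$ is real on $\h_\R$ and satisfies $(\alpha_j^\vee|h)=\varepsilon_j\alpha_j(h)$ with $\varepsilon_j>0$.

Let $x\mapsto x^*$ be the antilinear anti-automorphism with $e_j^*=f_j$ which fixes $\h_\R$. The \emph{unitary form} is
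$$\fk=\{x\in\g: x^*=-x\}=\ft\oplus\fp,\qquad \ft=i\h_\R,\quad \fp=\fk\cap(\n_-\oplus\n_+).$$
Fix $\rho^\vee\in\h_\R$ with $\alpha_j(\rho^\vee)=1$ for all $j$, and put $D:=i\rho^\vee\in\ft$. The eigenspaces $\g_k$, $k\in\Z$, of $\ad\rho^\vee$ are finite-dimensional, and $\g_0=\h$. We write $x_k$ for the component of $x$ in $\g_k$, and $\la k\ra:=1+|k|$.

\section{Smooth completions}\label{s1}

The hermitian form $(x|y^*)$ is positive definite on $\n_-\oplus\n_+$, and for dominant integral $\Lambda$ the module $L(\Lambda)$ has a scalar product for which $x^*$ is adjoint to $x$ (\cite[Thm.~11.7]{Ka90}). We extend the first form to a scalar product on $\g$ by declaring $\h$ orthogonal to $\n_\pm$ and choosing a euclidean structure on $\h_\R$.

Fix dominant weights $\Lambda_1,\dots,\Lambda_r$ generating $\h_\Z^*$, where $\Lambda_1$ is regular, and form the orthogonal sum
$$V:=\g\oplus L(\Lambda_1)\oplus\dots\oplus L(\Lambda_r).$$
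We grade $L(\Lambda)$ by giving the weight $\lambda$ the degree $(\lambda-\Lambda)(\rho^\vee)$. Then $V=\bigoplus_{m\in\Z}V_m$ is an orthogonal sum of finite-dimensional spaces with $\g_kV_m\subseteq V_{k+m}$. The following estimate goes back to \cite{KP84}. We prove it in Appendix~\ref{aA}.

\begin{proposition}\label{kp}
There is a constant $C>0$ with
$$\|xv\|\le C(1+|k|+|m|)\,\|x\|\,\|v\|\quad\mbox{for}\quad x\in\g_k,\ v\in V_m.$$
\end{proposition}

For $s\in\mathbb N_0$ we define
$$|x|_s:=\sum_k\la k\ra^s\|x_k\| \quad\mbox{on }\g,\qquad \|v\|_s^2:=\sum_m\la m\ra^{2s}\|v_m\|^2\quad\mbox{on }V.$$
On $\g$ the two families of norms define the same topology. We write $\g^\infty$, $\fk^\infty$, $\fp^\infty$, $V^\infty$ and $L(\Lambda)^\infty$ for the Fr\'echet completions, and $\fk^s$, $\fp^s$ for the Banach completions with respect to $|\cdot|_s$.

\begin{lemma}\label{est}
There are constants $c_s$ such that, for $x,y\in\g$ and $v\in V$,
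\begin{align}
\|xv\|_s&\le c_s|x|_{s+1}\|v\|_{s+1},\label{e1}\\
|[x,y]|_s&\le C|x|_0|y|_{s+1}+c_s|x|_{s+1}|y|_s,\qquad |[x,y]|_0\le 2C|x|_1|y|_1,\label{e2}\\
|\re\la xv,v\ra_s|&\le c_s|x|_{s+1}\|v\|_s^2\qquad\mbox{if } x\in\fk.\label{e3}
\end{align}
\end{lemma}

\begin{proof}
We have $\la k+m\ra\le\la m\ra+|k|\le\la k\ra\la m\ra$. With Proposition~\ref{kp}, this gives \eqref{e1} and the second part of \eqref{e2}. The first part follows from
$$(\la m\ra+|k|)^{s+1}\le\la m\ra^{s+1}+2^{s+1}\la k\ra^{s+1}\la m\ra^s.$$

Let $x\in\fk$. It is skew-hermitian on each $L(\Lambda)$. On $\g$ it is skew for the form $(u|v^*)$, which differs from the scalar product only by a form on $\h$. Since $\|[x,v]_0\|\le 2C|x|_1\|v\|_0$, we obtain \eqref{e3} for $s=0$.

For $s\ge1$, let $R$ act on $V_m$ as multiplication by $\la m\ra^s$. The inequality
$$|\la k+m\ra^s-\la m\ra^s|\,(\la m\ra+|k|)\le s\la k\ra^{s+1}\la m\ra^s$$
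implies $\|[R,x]v\|_0\le sC|x|_{s+1}\|v\|_s$. Now \eqref{e3} follows from
$$\la xv,v\ra_s=\la [R,x]v,Rv\ra_0+\la xRv,Rv\ra_0.\qedhere$$
\end{proof}

Thus $\fk^\infty$ is a Fr\'echet--Lie algebra acting continuously on $V^\infty$, and the lemma extends to the completions. The centralizer of $D$ in $\fk^\infty$ is $\ft$. Since the weights of $V$ span $\h^*$, it follows that the action is faithful.

\section{The group of evolution operators}\label{s2}

\begin{proposition}\label{ode}
For $\xi\in C(I,\fk^\infty)$, $w\in C(I,V^\infty)$ and $v_0\in V^\infty$, the problem
$$v'=\xi v+w,\qquad v(0)=v_0$$
has a unique $C^1$-solution $v=S(\xi,w,v_0)$. It satisfies
\begin{equation}\label{gron}
\|v(t)\|_s\le \exp\big(c_s\sup|\xi|_{s+1}\big)\big(\|v_0\|_s+\sup\|w\|_s\big),
\end{equation}
and $S$ is a smooth map into $C(I,V^\infty)$.
\end{proposition}

\begin{proof}
Every solution satisfies \eqref{gron}, by \eqref{e3} and Gronwall's Lemma. This proves uniqueness.

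Let $P_N$ be the projection onto $\bigoplus_{|m|\le N}V_m$, which is orthogonal for each $\la\cdot,\cdot\ra_s$. The solutions of the finite-dimensional problems
$$v_N'=P_N(\xi v_N+w),\qquad v_N(0)=P_Nv_0$$
therefore satisfy \eqref{gron} as well. By \eqref{e1}, their derivatives are bounded in each norm. Bounded subsets of $V^\infty$ are relatively compact because each $V_m$ is finite-dimensional. Hence a subsequence converges in $C(I,V^\infty)$, and its limit is a solution.

The map $S$ is linear in $(w,v_0)$, and uniqueness yields
$$S(\xi+\zeta,w,v_0)-S(\xi,w,v_0)=S\big(\xi+\zeta,\ \zeta S(\xi,w,v_0),\ 0\big).$$
In view of \eqref{gron}, $S$ is continuous and has the directional derivatives
$$dS(\xi,w,v_0)(\zeta,w_1,v_1)=S\big(\xi,\ \zeta S(\xi,w,v_0)+w_1,\ v_1\big).$$
By induction, $S$ is $C^k$ for each $k$.
\end{proof}

We put $\gamma_\xi(t)v_0:=S(\xi,0,v_0)(t)$ and $\Evol(\xi):=\gamma_\xi(1)$. This operator is invertible, with inverse $\Evol(\check\xi)$ for $\check\xi(t)=-\xi(1-t)$.

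\begin{definition}
Let $G\subseteq{\rm GL}(V^\infty)$ be the group generated by the operators $\Evol(\xi)$, $\xi\in C(I,\fk^\infty)$. We write $\Ad(g)$ for the restriction of $g\in G$ to the summand $\g^\infty$.
\end{definition}

By uniqueness of solutions, $\Ad(g)$ preserves $\fk^\infty$, and
\begin{equation}\label{conj}
gxg^{-1}=\Ad(g)x\quad\mbox{as operators on }V^\infty.
\end{equation}
Indeed, $(\Ad(\gamma_\xi)x)\gamma_\xi v$ and $\gamma_\xi xv$ solve the same initial value problem.

\begin{definition}
Let $N$ be a Fr\'echet manifold or an interval. A map $f:N\to G$ is \emph{admissible} if the maps $(p,v)\mapsto f(p)^{\pm1}v$ are smooth on $N\times V^\infty$ and there is a smooth $\fk^\infty$-valued $1$-form $\delta(f)$ with
$$d(fv)=\delta(f)fv\quad\mbox{for all } v\in V^\infty.$$
\end{definition}

The form $\delta(f)$ is unique because the action is faithful. Admissibility is a local property and is preserved by composition with smooth maps $N'\to N$. By \eqref{conj}, it is also preserved by products and inverses, with
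$$\delta(f_1f_2)=\delta(f_1)+\Ad(f_1)\delta(f_2).$$
An admissible path is determined by $\delta(f)$ and its initial value.

\begin{lemma}\label{evol}
The map $\Evol:C(I,\fk^\infty)\to G$ is admissible, and $\delta(\Evol)_0(\zeta)=\int_0^1\zeta\,dt$. For smooth $\xi$, the path $\gamma_\xi$ is admissible with $\delta(\gamma_\xi)=\xi$.
\end{lemma}

\begin{proof}
Let $u$ solve $u'=[\xi,u]+\zeta$, $u(0)=0$, in $\fk^\infty$. Then
$$(u\gamma_\xi v)'=\xi(u\gamma_\xi v)+\zeta\gamma_\xi v.$$
So the formula for $dS$ shows that $\delta(\Evol)_\xi(\zeta)=u(1)$. This is smooth in $(\xi,\zeta)$ by Proposition~\ref{ode}. For the last assertion, note that $\gamma_\xi(t)=\Evol(\xi_t)$ with $\xi_t(\tau)=t\xi(t\tau)$.
\end{proof}

For $x\in\fk^\infty$ we write $\exp x$ for the evolution of the constant curve $x$. An element $\exp a$, $a\in\ft$, acts on the weight space of weight $\lambda$ by $e^{\lambda(a)}$. Hence
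$$T:=\exp\ft\cong\ft/2\pi i\h_\Z$$
is a compact torus, and its inclusion into $G$ is admissible.

\section{The Lie group structure}\label{s3}

\subsection{A normal form near $D$}

We put $\varepsilon:=1/(16C)$ and $U:=\{x\in\fk^\infty:|x|_1<\varepsilon\}$. For $x\in U$ we consider the operator
$$L_x:\fp^\infty\to\fp^\infty,\qquad L_x\xi:=\pr_\fp[\xi,D+x].$$

\begin{lemma}\label{ell}
Each $L_x$ is bijective, and $(x,w)\mapsto L_x^{-1}w$ is smooth on $U\times\fp^\infty$. The map
$$\eta(x,w):=\pr_\ft[L_x^{-1}w,\,D+x]$$
extends smoothly to $\{x\in\fk^1:|x|_1<\varepsilon\}\times\fp^0$ and satisfies $\|\eta(x,w)\|\le\frac12|w|_0$.
\end{lemma}

\begin{proof}
The operator $L_0$ multiplies the component of degree $k\ne0$ by $-ik$. It is therefore an isomorphism $\fp^{s+1}\to\fp^s$ with $|L_0\xi|_s\ge\frac12|\xi|_{s+1}$.

For $|x|_1<\varepsilon$, the second part of \eqref{e2} shows that $L_x:\fp^1\to\fp^0$ is invertible, with $|\xi|_1\le4|L_x\xi|_0$. Since $\pr_\ft[\xi,D]=0$, we get
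$$\|\eta(x,w)\|\le 8C\varepsilon|w|_0=\tfrac12|w|_0.$$
For $x\in U$, the first part of \eqref{e2} gives
$$\tfrac14|\xi|_{s+1}\le|L_{tx}\xi|_s+c_s|x|_{s+1}|\xi|_s\quad\mbox{for } t\in I.$$
By induction on $s$ we obtain $|\xi|_{s+1}\le c(s,x)|L_{tx}\xi|_s$, uniformly in $t$. The method of continuity now shows that $L_x:\fp^{s+1}\to\fp^s$ is invertible for each $s$. The smoothness assertions follow because $x\mapsto L_x$ is a continuous affine map into the bounded operators and inversion of bounded operators is smooth.
\end{proof}

Let $\Omega:=\{y\in\fp^\infty:|y|_1<\varepsilon/2\}$. For $y\in\Omega$ we solve the differential equation
$$h_y'(t)=\eta\big(ty+h_y(t),\,y\big),\qquad h_y(0)=0$$
in the finite-dimensional space $\ft$. As long as the solution exists, $\|h_y(t)\|\le\frac12|y|_0$. Therefore it exists on $I$, and $x_y(t):=ty+h_y(t)$ stays in $U$. The equation depends smoothly on $y$ as a parameter in the Banach space $\fp^1$, so that $h_y(t)$ is smooth in $(t,y)$. We define
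$$\xi_y(t):=L_{x_y(t)}^{-1}y,\qquad \sigma(y):=\Evol(\xi_y),\qquad H(y):=h_y(1).$$
Then $\sigma:\Omega\to G$ is admissible by Lemmas~\ref{evol} and~\ref{ell}, with
$$\sigma(0)=\1\quad\mbox{and}\quad\delta(\sigma)_0=L_0^{-1}.$$
By construction $x_y'=[\xi_y,D+x_y]$, and hence
\begin{equation}\label{graph}
\Ad(\sigma(y))D=D+y+H(y),\qquad \|H(y)\|\le\tfrac12|y|_0.
\end{equation}
Since $\Ad(T)$ fixes $D$ and preserves $\fp^\infty$ and all norms, we also have
\begin{equation}\label{equi}
t\sigma(y)t^{-1}=\sigma(\Ad(t)y)\quad\mbox{for } t\in T.
\end{equation}

\begin{lemma}[Normal Form Lemma]\label{nf}
Let $\gamma:I\to G$ be an admissible path with $\gamma(0)\in\sigma(\Omega)T$, and assume that $y(t):=\pr_\fp\Ad(\gamma(t))D$ lies in $\Omega$ for all $t$. Then $\beta:=\sigma(y)^{-1}\gamma$ satisfies $\delta(\beta)\in\ft$, and
$$\gamma(t)=\sigma(y(t))\exp\Big(\int_0^t\delta(\beta)\Big)\beta(0)\in\sigma(y(t))T.$$
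\end{lemma}

\begin{proof}
First let $g(t)$ be any admissible path for which $x:=\Ad(g)D-D$ lies in $U$. The space $\Ad(g)\ft$ commutes with $D+x$. It meets $\fp^\infty$ trivially because $L_x$ is injective, and its dimension is the codimension of $\fp^\infty$. Thus
$$\fk^\infty=\fp^\infty\oplus\Ad(g)\ft.$$
It follows that $x'=[\delta(g),D+x]=[\xi,D+x]$ for some $\xi\in\fp^\infty$. Then $\xi=L_x^{-1}\pr_\fp x'$, and we arrive at
\begin{equation}\label{key}
\pr_\ft x'=\eta(x,\pr_\fp x').
\end{equation}

Now compare $\Ad(\gamma)D-D$ and $\Ad(\sigma(y))D-D$. Both curves have the $\fp$-component $y$. By \eqref{graph}, the second one lies in $U$, and they agree for $t=0$. Near any point where they agree, \eqref{key} shows that both $\ft$-components solve the ordinary differential equation $h'=\eta(y+h,y')$. The set on which the curves agree is therefore open and closed, hence all of $I$.

We conclude that $\Ad(\beta)D=D$. Differentiation gives $[\delta(\beta),D]=0$, i.e., $\delta(\beta)\in\ft$. Since $\ft$ is abelian and $\beta(0)\in T$, the formula follows.
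\end{proof}

\subsection{Charts}

\begin{theorem}\label{lie}
The group $G$ carries the structure of a connected regular Fr\'echet--Lie group with Lie algebra $\fk^\infty$ for which the smooth maps into $G$ are the admissible ones. The map
$$\Phi:\Omega\times T\to G,\qquad (y,t)\mapsto\sigma(y)t$$
is a diffeomorphism onto an open subset.
\end{theorem}

\begin{proof}
The map $\Phi$ is admissible. It is injective because $y=\pr_\fp\Ad(\Phi(y,t))D$.

Let $f:N\to G$ be admissible with $f(p_0)\in{\rm im}\,\Phi$. The function $y(p):=\pr_\fp\Ad(f(p))D$ is smooth, so that it has values in $\Omega$ on a convex coordinate neighborhood of $p_0$. We put $\beta:=\sigma(y)^{-1}f$ on this neighborhood and apply Lemma~\ref{nf} to the segments starting in $p_0$. This gives
$$f(p)=\Phi\big(y(p),\exp(a(p))\beta(p_0)\big),\qquad a(p)=\int_0^1\delta(\beta)_{p_0+t(p-p_0)}(p-p_0)\,dt\in\ft.$$
The function $a$ is smooth. Hence $f^{-1}({\rm im}\,\Phi)$ is open, and $\Phi^{-1}\circ f$ is smooth on this set.

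Applied to the admissible maps $g_1^{-1}g_2\Phi$, this shows that the maps $g\Phi$, $g\in G$, are smoothly compatible. They define a manifold structure on $G$, and the same observation shows that a map into $G$ is smooth if and only if it is admissible. The continuous functions $g\mapsto gv$ separate the points, so that $G$ is Hausdorff. Multiplication and inversion are smooth because products and inverses of admissible maps are admissible. The paths $\tau\mapsto\Evol(\tau\xi)$ show that $G$ is connected.

The map $\delta(\Phi)_{(0,\1)}(w,a)=L_0^{-1}w+a$ is a topological isomorphism $\fp^\infty\times\ft\to\fk^\infty$. We use it to identify $T_\1(G)$ with $\fk^\infty$. Then $\delta$ is the usual right logarithmic derivative. By the product rule, conjugation by $g$ induces $\Ad(g)$ on $T_\1(G)$. Differentiating in $g$ shows that the Lie bracket is that of $\fk^\infty$. Regularity now follows from Lemma~\ref{evol}.
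\end{proof}

In particular, $G\to G/T$ is a locally trivial principal $T$-bundle. The action on each $L(\Lambda_j)^\infty$ is smooth, and it is isometric because $\fk^\infty$ acts by skew-hermitian operators.

\begin{corollary}\label{cor:split}
Let $x\mapsto\bar x$ be the conjugation of $\g$ with respect to its split real form. Then $\{x\in\fk^\infty:\bar x=x\}$ is the Lie algebra of a regular Lie subgroup of $G$.
\end{corollary}

\begin{proof}
The conjugation extends to a graded antilinear isometry of $V$ fixing the highest weight vectors. It induces an involution of $G$ mapping $\Evol(\xi)$ to $\Evol(\bar\xi)$. From $\bar D=-D$ we derive $h_{-\bar y}=h_y$ and $\xi_{-\bar y}=\overline{\xi_y}$. So the involution maps $\Phi(y,t)$ to $\Phi(-\bar y,t^{-1})$, and its fixed point group is a submanifold with the asserted Lie algebra. This group contains the evolutions of all curves in its Lie algebra, hence is regular.
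\end{proof}

\begin{remark}\label{rem:opt}
Assume that $\dim\g=\infty$, so that $\g_k\ne0$ for all $k$.

(a) No Banach--Lie algebra contains $\fk$, because the eigenvalues of $\ad D$ are unbounded.

(b) Neither $\g^\infty$ nor its split real form is the Lie algebra of a Lie group with an exponential function. Otherwise the continuous operator $\Ad(\exp\rho^\vee)$ would act on $\g_k$ by $e^k$, and $e^k$ would be bounded by a polynomial in $k$.
\end{remark}

\section{Comparison with the algebraic flag variety}\label{s4}

Let $\fk_j\cong\mathfrak{su}_2$ be spanned by $i\alpha_j^\vee$, $e_j-f_j$ and $i(e_j+f_j)$. Since $G$ is regular, the inclusion of $\fk_j$ integrates to a smooth homomorphism $\varphi_j:\SU_2\to G$, whose image we call $K_j$. It preserves $V$, on which $\fk_j$ acts locally finitely. The group $\Km$ generated by $T$ and the $K_j$ is the Kac--Peterson group, realized on $V$.

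\begin{lemma}\label{dense}
$\Km$ is dense in $G$.
\end{lemma}

\begin{proof}
The span of $\Ad(\Km)(\ft+\sum_j\fk_j)$ is invariant under $\ad\ft$ and all $\ad\fk_j$, hence equal to $\fk$. Taking products of one-parameter groups, we find for each $x\in\fk$ a smooth curve $c_x$ in $G$ with values in $\Km$, $c_x(0)=\1$ and $\delta(c_x)(0)=x$.

Let $\gamma$ be a smooth path from $\1$ to a given $g\in G$. We approximate $\delta(\gamma)$ by step functions with values in $\fk$, subdivide the steps, and concatenate right translates of short pieces of the curves $c_x$. This yields continuous, piecewise smooth paths $\gamma_\nu$ in $\Km$, starting in $\1$, with $\delta(\gamma_\nu)\to\delta(\gamma)$ uniformly in each norm.

For $\beta_\nu:=\gamma^{-1}\gamma_\nu$ we have
$$\delta(\beta_\nu)=\Ad(\gamma)^{-1}\big(\delta(\gamma_\nu)-\delta(\gamma)\big)\to0$$
uniformly. The curve $v_\nu:=\Ad(\beta_\nu)D-D$ solves $v_\nu'=[\delta(\beta_\nu),v_\nu]+[\delta(\beta_\nu),D]$. By \eqref{e3} and Gronwall's Lemma, it tends to $0$ uniformly. For large $\nu$, Lemma~\ref{nf} applies to each smooth piece and gives $\beta_\nu(1)\in\sigma(y_\nu)T$ with $y_\nu\to0$. The elements $g\sigma(y_\nu)\in\gamma_\nu(1)T\subseteq\Km$ converge to $g$.
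\end{proof}

Let $v_\Lambda$ be a highest weight vector for the regular weight $\Lambda:=\Lambda_1$. The flag variety
$$F:=\Km[v_\Lambda]\subseteq\bP(L(\Lambda))$$
carries the CW topology described in Appendix~\ref{aB}. The map
$$\iota:F\to G/T,\qquad k[v_\Lambda]\mapsto kT$$
is continuous, because each closed cell is a quotient of a product of groups $K_j$.

\begin{lemma}\label{inj}
If $\sigma(y)$ fixes the line $[v_\Lambda]$, then $y=0$. Consequently, two continuous curves in $G/T$ coincide if they have the same initial point and the same image under $gT\mapsto g[v_\Lambda]$ at all times.
\end{lemma}

\begin{proof}
For $x\in\g_{-\alpha}$, $\alpha>0$, we have $\|xv_\Lambda\|^2=(\Lambda|\alpha)\|x\|^2\|v_\Lambda\|^2$ with $(\Lambda|\alpha)>0$. So the stabilizer of the line in $\fk^\infty$ is $\ft$. If $\sigma(y)$ fixes the line, then $\Ad(\sigma(y))D\in\ft$, and $y=0$ by \eqref{graph}. Since $\sigma(\Omega)T$ is open, the set on which the two curves agree is open and closed.
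\end{proof}

For $s\ge1$ and $0<r\le\varepsilon/2$ we put
$$B:=\{y\in\fp^\infty:|y|_s<r\}\subseteq\Omega,\qquad N_{s,r}:=(\sigma(B)T)^{-1}.$$
By \eqref{equi} and Theorem~\ref{lie}, $N_{s,r}=\sigma(B)^{-1}T$ is open and $N_{s,r}/T\cong B$ is contractible. These sets form a neighborhood basis of $T$ in $G$.

The flow in the next proof is of Toda type. It is the analog of the energy flow on a loop group (cf.\ \cite[Ch.~8]{PS86}).

\begin{proposition}\label{contr}
For each $s\ge1$ and each sufficiently small $r$, the subset $\iota^{-1}(N_{s,r}/T)$ of $F$ is contractible.
\end{proposition}

\begin{proof}
We enlarge $s$ in no way and choose $r$ such that $4(C+c_s)r\le1$. We claim that the flow $\phi_\tau:=e^{\tau\rho^\vee}$, $\tau\ge0$, on $F$ preserves $\iota^{-1}(N/T)$ for $N:=N_{s,r}$.

For $z\in\fk$ we write $z=y_-+z_0+y_+$ with $y_\pm\in\n_\pm$, and we put $y:=y_-+y_+$ and $Jy:=i(y_+-y_-)\in\fp$. Consider the equation
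\begin{equation}\label{lax}
z'=[z,Jy].
\end{equation}
Its right hand side lies in $\fk$ and equals $[z,2iy_++iz_0]$. It therefore preserves each of the finite-dimensional spaces $\fk\cap\bigoplus_{|k|\le m}\g_k$.

Let $g\in\Km\cap N$, and let $z(\tau)$ be the maximal solution of \eqref{lax} with $z(0)=\Ad(g)^{-1}D\in\fk$. Define the smooth curve $g(\tau)$ by $\delta(g(\tau)^{-1})=-Jy(\tau)$ and $g(0)=g$. Then $z(\tau)=\Ad(g(\tau))^{-1}D$.

As long as $y(\tau)$ stays in $B$, Lemma~\ref{nf} shows that $g(\tau)\in N$ and that $z=D+x$ with $x=y+H(y)$. The components of $y$ satisfy
$$y_k'=-|k|y_k+[x,Jy]_k.$$
By \eqref{e2} and \eqref{graph}, the upper right derivative of $|y|_s$ is at most
$$-\tfrac12|y|_{s+1}+2(C+c_s)|y|_s|y|_{s+1}\le0.$$
Hence $y$ never leaves $B$ and $z$ remains bounded. The solution exists for all $\tau\ge0$, and $g(\tau)\in N$.

Since $Jy\,v_\Lambda=-izv_\Lambda+i\Lambda(z_0)v_\Lambda$ and $g(\tau)zg(\tau)^{-1}=i\rho^\vee$, we have
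$$\frac d{d\tau}g(\tau)v_\Lambda=\big(\rho^\vee+i\Lambda(z_0)\big)g(\tau)v_\Lambda.$$
Solving this equation degree by degree gives $g(\tau)[v_\Lambda]=\phi_\tau(g[v_\Lambda])$. By Lemma~\ref{inj}, $\iota(\phi_\tau(g[v_\Lambda]))=g(\tau)T\in N/T$. This proves the claim.

It remains to see that the flow converges to $[v_\Lambda]$. The function $|y|_0$ is at most $|y|_s$. If $r$ is so small that the last displayed bound is at most $-\frac14|y|_{s+1}$, then $y(\tau)\to0$ in the finite-dimensional space containing it. We shrink $r$ accordingly. By \eqref{equi}, $g(\tau)T$ then converges to $T$, so that $\phi_\tau(g[v_\Lambda])\to[v_\Lambda]$. As $\phi_\tau$ rescales the homogeneous components, this is only possible if $\la gv_\Lambda,v_\Lambda\ra\ne0$.

On the set of lines not orthogonal to $v_\Lambda$, the flow extends continuously to $\tau=\infty$ with constant value $[v_\Lambda]$. This holds on each closed cell, and hence for the CW topology. We thus obtain a contraction of $\iota^{-1}(N/T)$.
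\end{proof}

\begin{theorem}\label{whe}
The map $\iota:F\to G/T$ is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Consider the open sets $kN/T$, where $k\in\Km$ and $N$ is as in Proposition~\ref{contr}. They and their inverse images are contractible. They also form a basis of the topology. In fact, let $O\subseteq G$ be open with $OT=O$, and let $g\in O$. As $T$ is compact, there is an $N$ with $gN^{-1}N\subseteq O$. By Lemma~\ref{dense} we find $k\in\Km\cap gN^{-1}$, and then $g\in kN\subseteq O$. Now McCord's Theorem~\ref{mcc} applies.
\end{proof}

\section{Period maps}\label{s5}

The last assertion below extends Bott's description of $\pi_3$ of a compact Lie group, which plays the same role in \cite[App.~B]{NW09}.

\begin{proposition}\label{pi}
We have $\pi_1(G)\cong\h_\Z/\sum_j\Z\alpha_j^\vee$ and $\pi_2(G)=0$. The group $\pi_3(G)$ is generated by the classes $[\varphi_j]$.
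\end{proposition}

\begin{proof}
The $3$-skeleton of $F$ is the wedge of the $2$-spheres $S_j=K_j[v_\Lambda]$. Hence $G/T$ is simply connected, and $\pi_2(G/T)$ is free on the classes $[S_j]$. The connecting map to $\pi_1(T)\cong\h_\Z$ sends $[S_j]$ to $\pm\alpha_j^\vee$, as one sees in $\SU_2$. The long exact homotopy sequence gives the first two assertions and $\pi_3(G)\cong\pi_3(F)$.

The group $\pi_3(F)$ is a quotient of $\pi_3(\bigvee_jS_j)$. It is therefore generated by the Hopf classes $\eta_j$ of the $S_j$ and by the Whitehead products $[S_j,S_k]$, $j\ne k$. The class $\eta_j$ is the image of $\pm[\varphi_j]$. The multiplication map
$$E:=K_jT\times_TS_k\to F$$
is defined on a $2$-sphere bundle over $S_j$ with a section. It maps the section onto $S_j$ and the fiber onto $S_k$, both homeomorphically. Since $\pi_3(E)$ is the direct sum of the third homotopy groups of section and fiber, $[S_j,S_k]\in\Z\eta_j+\Z\eta_k$.
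\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
In view of Theorem~\ref{lie}, Lemma~\ref{dense}, Theorem~\ref{whe} and Proposition~\ref{pi}, only (1) remains. Add the given module $L(\Lambda)$ to $V$, and let $G'$ be the resulting Lie group. Both groups have charts of the form $\Phi$ with the same torus, so that the surjective restriction homomorphism $G'\to G$ is a covering. By Proposition~\ref{pi}, both fundamental groups are the same quotient of $\pi_1(T)$. Hence the covering is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The form $\kappa$ is real, invariant and continuous on $\fk^\infty$. Let $C(\kappa)^l$ be the closed left invariant $3$-form on $G$ defined by $\kappa([x,y],z)$. On $\fk_j$ we have $\kappa(i\alpha_j^\vee,i\alpha_j^\vee)=2\varepsilon_j$. For $\varepsilon_j=1$, the form $\varphi_j^*C(\kappa)^l$ is four times the volume form of the unit sphere $\SU_2=\bS^3$. Thus
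$$\int_{\SU_2}\varphi_j^*C(\kappa)^l=\pm8\pi^2\varepsilon_j.$$
By Proposition~\ref{pi}, the periods of $C(\kappa)^l$ on $\pi_3(G)$ form the group $8\pi^2\sum_j\Z\varepsilon_j$.

The group $\tilde G$ is $2$-connected. Therefore $C^\infty(\bS^1,\tilde G)$ is $1$-connected, and its second homotopy group is $\pi_3(G)$. Formula \eqref{trans} now shows that the period group of $\omega$ is $4\pi^2\sum_j\Z\varepsilon_j$. It is discrete if and only if the $\varepsilon_j$ are commensurable, and Theorem~\ref{crit} applies. Finally, $\varepsilon_j/\varepsilon_k$ is a quotient of two entries of the Cartan matrix whenever $j$ and $k$ are adjacent in the Dynkin diagram.
\end{proof}

\begin{remark}
By \cite{MN03}, the cocycle $[\kappa(f_1,df_2)]$ with values in $\Omega^1(M)/dC^\infty(M)$ integrates for every compact manifold $M$ if it does so for the circle. For commensurable $\varepsilon_j$ we thus obtain central Lie group extensions of all current groups $C^\infty(M,\tilde G)_0$.
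\end{remark}

\appendix

\section{Appendix: The Kac--Peterson estimate}\label{aA}

\begin{proof}[Proof of Proposition~\ref{kp}]
Let $u$ run through an orthonormal basis of $\n_+$ consisting of root vectors, and let $\rho\in\h_\R^*$ satisfy $\rho(\alpha_j^\vee)=1$. Weights of degree $m$ have norm $O(\la m\ra)$, which settles the case $k=0$.

On the weight space of weight $\lambda$ in $L(\Lambda)$, the Casimir identity (\cite[Cor.~2.6]{Ka90}) reads
$$2\sum_uu^*u=(\Lambda+\rho|\Lambda+\rho)-(\lambda+\rho|\lambda+\rho).$$
So $\sum_u\|uv\|^2\le c\la m\ra^2\|v\|^2$ for $v\in L(\Lambda)$ of degree $m$. The Cauchy--Schwarz inequality gives the estimate for $k>0$. For $k<0$ it follows by taking adjoints.

For the adjoint module, let $z\mapsto z_-$ be the projection onto $\n_-$. By \cite[\S11.6]{Ka90},
$$\sum_u[u^*,[u,z]_-]=\big(2(\rho|\alpha)-(\alpha|\alpha)\big)z\quad\mbox{for } z\in\g_{-\alpha},\ \alpha>0.$$
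Hence $\sum_u\|[u,z]_-\|^2\le cm^2\|z\|^2$ for $z\in\g_{-m}$, $m>0$. It follows that
$$\|[x,z]\|\le \sqrt c\,m\|x\|\|z\|\quad\mbox{for } x\in\g_k,\ 0<k<m.$$

Now consider the alternating form $([x,y]|z)$ on homogeneous elements whose degrees add up to $0$, and let $m$ be the largest absolute value of these degrees. If no degree vanishes, we may apply $*$ and permute the arguments so that only $z$ has negative degree. The preceding estimate then bounds the form by $\sqrt c\,m\|x\|\|y\|\|z\|$. If one argument lies in $\h$, the case $k=0$ gives a bound of the same type. The pairing of $\g_k$ with $\g_{-k}$ is isometric for $k\ne0$ and non-degenerate on the finite-dimensional space $\h$. The assertion follows by duality.
\end{proof}

\section{Appendix: Flag varieties and central extensions}\label{aB}

We use the following facts on $F=\Km[v_\Lambda]$ for regular dominant $\Lambda$ (\cite{PK83}, \cite{KP85}, \cite[Ch.~7]{Ku02}). The stabilizer of $[v_\Lambda]$ in $\Km$ is $T$, and $F$ is also the orbit of the complex Kac--Moody group. It is a CW complex, on which $\Km$ acts by homeomorphisms, with one cell of dimension $2\ell(w)$ for each element $w$ of the Weyl group. For a reduced expression $w=s_{j_1}\cdots s_{j_\ell}$, the closed cell is $K_{j_1}\cdots K_{j_\ell}[v_\Lambda]$. It is a compact subvariety of a finite-dimensional projective subspace and is invariant under $e^h$, $h\in\h$.

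\begin{theorem}[{\cite[Thm.~6]{Mc66}}]\label{mcc}
A continuous map $f:X\to Y$ is a weak homotopy equivalence if $f^{-1}(O)\to O$ is one for all $O$ in some basis of the topology of $Y$.
\end{theorem}

For a Lie group $L$ and a continuous real $2$-cocycle $\omega$ on its Lie algebra, integration of the left invariant $2$-form defines the period homomorphism $\per_\omega:\pi_2(L)\to\R$.

\begin{theorem}[{\cite[Sect.~7]{Ne02}}]\label{crit}
If $L$ is $1$-connected, then $\omega$ integrates to a central Lie group extension of $L$ if and only if the image of $\per_\omega$ is discrete.
\end{theorem}

Let $L=C^\infty(\bS^1,K)$ for a Lie group $K$, and let $\omega$ be the cocycle of Theorem~\ref{B}. If $f:\bS^2\to L$ is smooth and $\tilde f:\bS^1\times\bS^2\to K$ is the associated map, then
\begin{equation}\label{trans}
\per_\omega([f])=\frac12\int_{\bS^1\times\bS^2}\tilde f^*C(\kappa)^l
\end{equation}
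by \cite[Sect.~2.2]{NW09}. In that paper $K$ is locally exponential, but the proof of \eqref{trans} uses only the Maurer--Cartan equation and Stokes' Theorem. It therefore applies to every Lie group $K$.

\begin{thebibliography}{GW84}
\bibitem[Fr84]{Fr84} I.~B.~Frenkel, \emph{Orbital theory for affine Lie algebras}, Invent. Math. 77 (1984), 301--352.
\bibitem[GN26]{GN26} H.~Gl\"ockner and K.-H.~Neeb, \emph{Infinite-Dimensional Lie Groups}, arXiv:2602.12362.
\bibitem[GW84]{GW84} R.~Goodman and N.~R.~Wallach, \emph{Structure and unitary cocycle representations of loop groups and the group of diffeomorphisms of the circle}, J. Reine Angew. Math. 347 (1984), 69--133.
\bibitem[Ka90]{Ka90} V.~G.~Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem[KP84]{KP84} V.~G.~Kac and D.~H.~Peterson, \emph{Unitary structure in representations of infinite-dimensional Lie algebras and a convexity theorem}, Invent. Math. 76 (1984), 1--14.
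\bibitem[KP85]{KP85} V.~G.~Kac and D.~H.~Peterson, \emph{Defining relations of certain infinite dimensional groups}, Ast\'erisque, hors s\'erie (1985), 165--208.
\bibitem[Ku02]{Ku02} S.~Kumar, \emph{Kac--Moody Groups, their Flag Varieties and Representation Theory}, Birkh\"auser, 2002.
\bibitem[Le03]{Le03} J.~Leslie, \emph{On a diffeological group realization of certain generalized symmetrizable Kac--Moody Lie algebras}, J. Lie Theory 13 (2003), 427--442.
\bibitem[MN03]{MN03} P.~Maier and K.-H.~Neeb, \emph{Central extensions of current groups}, Math. Ann. 326 (2003), 367--415.
\bibitem[Mc66]{Mc66} M.~C.~McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966), 465--474.
\bibitem[Mi84]{Mi84} J.~Milnor, \emph{Remarks on infinite-dimensional Lie groups}, in: Relativity, Groups and Topology II, North-Holland, 1984, 1007--1057.
\bibitem[Mo65]{Mo65} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.
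\bibitem[Ne02]{Ne02} K.-H.~Neeb, \emph{Central extensions of infinite-dimensional Lie groups}, Ann. Inst. Fourier 52 (2002), 1365--1442.
\bibitem[Ne06]{Ne06} K.-H.~Neeb, \emph{Towards a Lie theory of locally convex groups}, Jpn. J. Math. 1 (2006), 291--468.
\bibitem[NW09]{NW09} K.-H.~Neeb and C.~Wockel, \emph{Central extensions of groups of sections}, Ann. Global Anal. Geom. 36 (2009), 381--418.
\bibitem[PK83]{PK83} D.~H.~Peterson and V.~G.~Kac, \emph{Infinite flag varieties and conjugacy theorems}, Proc. Nat. Acad. Sci. USA 80 (1983), 1778--1782.
\bibitem[PS86]{PS86} A.~Pressley and G.~Segal, \emph{Loop Groups}, Oxford Univ. Press, 1986.
\bibitem[Ro89]{Ro89} E.~Rodriguez-Carrington, \emph{Lie groups associated to Kac--Moody Lie algebras: an analytic approach}, in: Infinite-Dimensional Lie Algebras and Groups, World Scientific, 1989.
\bibitem[Su88]{Su88} K.~Suto, \emph{Groups associated with unitary forms of Kac--Moody algebras}, J. Math. Soc. Japan 40 (1988), 85--104.
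\bibitem[Su91]{Su91} K.~Suto, \emph{Exponentials of certain completions of the unitary form of a Kac--Moody algebra}, J. Math. Kyoto Univ. 31 (1991).
\bibitem[TL99]{TL99} V.~Toledano Laredo, \emph{Integrating unitary representations of infinite-dimensional Lie groups}, J. Funct. Anal. 161 (1999), 478--508.
\end{thebibliography}

\end{document}
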